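\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{question}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title[Birational Torelli theorem for symmetric powers]{Birational Torelli theorem for symmetric powers and punctual Hilbert schemes}
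\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a non-uniruled complex variety of dimension $\geq 2$ is determined, up to birational equivalence, by the function field of any one of its symmetric powers. The only exceptions are K3 surfaces. This completes the birational classification of Hilbert schemes of points on surfaces. Except for surfaces of Kodaira dimension $0$, we also describe all birational maps between the $n$-th symmetric powers of such varieties for $n\geq 3$. Finally, we prove a stable birational version of the conjecture of Dey--Mukherjee--Pahari for every non-uniruled variety of dimension $\geq 2$.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex and integral, and are projective unless they are open subsets or occur in a local family. The $n$-th symmetric power of a variety $X$ is $X^{(n)}=X^n/S_n$. When $X$ is a smooth surface, the Hilbert scheme of points $X^{[n]}$ is a resolution of $X^{(n)}$ by \cite{Fo}.

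Much recent work asks what these spaces remember about $X$. By \cite{BSV1}, a smooth variety of dimension $\geq 2$ is recovered from $X^{(n)}$ as its deepest singular stratum. For surfaces, the reconstruction of $X$ from $X^{[n]}$ was studied in \cite{BOR}, \cite{Ha} and \cite{BSV2}, and Sarkar \cite{Sa2} proved that $X^{[n]}$ determines $X$ unless $X$ is a K3 surface. In \cite{Sa1}, the starting point of this paper, Sarkar showed that $\prod_iX^{[a_i]}$ and $\prod_iX^{(a_i)}$ each determine the integers $a_i$, settling a conjecture of \cite{DMP}.

These results concern isomorphisms. For curves, the classical theorem is birational: Martens \cite{Mt} extended Torelli's theorem by showing that a curve $C$ of genus $g$ is determined by the function field of $C^{(n)}$, for any $n<g$. This suggests the following.

\begin{question}\label{q}
Let $X,Y$ be varieties of dimension $\geq 2$ and let $n,m\geq 2$. If $X^{(n)}$ is birational to $Y^{(m)}$, must $n=m$, and must $X$ be birational to $Y$?
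\end{question}

A birational map need not respect the singular strata or the Hilbert--Chow divisor, and the answer can be negative. There are non-isomorphic K3 surfaces with birational Hilbert schemes, see \cite{Yo}, \cite{MMY}. Ruled surfaces over different curves with isomorphic Jacobians give further examples. Our main result says that among non-uniruled varieties, K3 surfaces are the only source of counterexamples.

\begin{maintheorem}\label{A}
Let $X,Y$ be varieties of dimension $\geq 2$, with $X$ not uniruled, and let $n,m\geq 2$. Suppose $X^{(n)}$ is birational to $Y^{(m)}$. Then $n=m$, and either $X$ is birational to $Y$, or both are birational to K3 surfaces.
\end{maintheorem}

Together with \cite{Mt} and the Torelli theorem for hyperk\"ahler manifolds in the form given by Markman \cite{Mk}, this classifies Hilbert schemes of points on all surfaces.

\begin{maintheorem}\label{B}
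Let $X,Y$ be smooth projective surfaces and $n\geq 2$. Then $X^{[n]}$ is birational to $Y^{[n]}$ if and only if one of the following holds:
\begin{enumerate}
\item $X$ is birational to $Y$,
\item the minimal models of $X$ and $Y$ are K3 surfaces, and there is a Hodge isometry of their Mukai lattices taking $(1,0,1-n)$ to $(1,0,1-n)$,
\item $X$ and $Y$ are birationally ruled, and their Albanese varieties are isomorphic and of dimension $\leq n$.
\end{enumerate}
\end{maintheorem}

Let us outline the proof of Theorem \ref{A}. In dimension $\geq 3$, symmetric powers of terminal varieties are terminal, so on suitable models our birational map is an isomorphism in codimension one. In \S4 we show that a small modification of a symmetric power is again a symmetric power. Hence the map is biregular on other, possibly singular, models, which are treated in \S3. No conjecture of the minimal model program is needed. Surfaces of positive Kodaira dimension are reduced to \S3 using pluricanonical maps.

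For bielliptic and Enriques surfaces we have no control of the Hilbert--Chow divisor, and we reconstruct the surface without it. In \S5 we find an \'etale quotient of a bielliptic surface inside $X^{[n]}$ as a fixed locus, and detect it by a valuation of minimal discrepancy. In \S6 we deform the birational map over the moduli space of Enriques surfaces, and recover the period point of $X$ from the periods of the volume form on the double cover of $X^{[n]}$.

The first method also describes the maps themselves. The next theorem is a birational counterpart of the results on natural automorphisms in \cite{BOR} and \cite{BSV2}.

\begin{maintheorem}\label{C}
Let $X$ be a non-uniruled variety of dimension $\geq 2$ which is not a surface of Kodaira dimension $0$. Let $n\geq 3$ and let $\phi:X^{(n)}\dashrightarrow Y^{(n)}$ be birational. After replacing $X$ and $Y$ by suitable birational models, there are an isomorphism $h:X\to Y$ and a morphism $\beta$ from $X$ to the abelian variety $\Aut^0(Y)$ such that
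\begin{equation}\label{twist}
\phi\Big(\sum_i[x_i]\Big)=\sum_i\big[b\cdot h(x_i)\big],\qquad b=\sum_j\beta(x_j).
\end{equation}
In particular, $\Bir(X^{(n)})=\Bir(X)$ if $q(X)=0$ or $X$ is of general type.
\end{maintheorem}

Lastly, in the non-uniruled case the hypothesis of \cite[Theorems B and C]{Sa1} can be weakened from isomorphism to stable birational equivalence.

\begin{maintheorem}\label{D}
Let $X$ be a non-uniruled variety of dimension $\geq 2$, and let $a_1,\dots,a_r$, $b_1,\dots,b_s$ be positive integers. If $\prod_iX^{(a_i)}$ is stably birational to $\prod_jX^{(b_j)}$, then the multisets $\{a_i\}$ and $\{b_j\}$ coincide. The classes $[X^{(n)}]$, $n\geq 1$, are algebraically independent over $\Z$ in the Grothendieck ring of varieties.
\end{maintheorem}

Stable birational types of symmetric powers were studied through differential forms and plurigenera in \cite{LL}, \cite{Li} and \cite{Sh}. The conclusion of Theorem \ref{D} was obtained for a particular unirational sixfold in \cite{HB}.

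The proofs of Theorems \ref{A}--\ref{D} are completed in \S7.

\section{Notations and conventions}

\begin{itemize}
\item We write $X\sim Y$ if $X$ and $Y$ are birational. The invariants $q$, $\kappa$ and $\Alb$ are those of a smooth model. Canonical singularities are rational, so a rational map from a variety with canonical singularities to an abelian variety is a morphism.

\item A birational map of normal varieties is \emph{small} if it is an isomorphism in codimension one.

\item A variety $V$ with terminal singularities is \emph{quasi-minimal} if $K_V$ is a limit of movable $\Q$-Cartier $\Q$-divisors. By \cite[\S4]{PS}, which rests on \cite{BCHM}, every non-uniruled variety has a quasi-minimal model, and every birational map between quasi-minimal varieties is small.

\item If $V,V'$ are not uniruled, every birational map $V\times\PP^a\dashrightarrow V'\times\PP^b$ lies over a birational map $V\dashrightarrow V'$. This is the uniqueness of the maximal rationally connected quotient.

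\item For a smooth surface $X$ and $n\geq2$, the Hilbert--Chow morphism $X^{[n]}\to X^{(n)}$ is crepant, with irreducible exceptional divisor $\Delta_X$. We have $\pi_1(X^{[n]})=H_1(X)$, $\Alb(X^{[n]})=\Alb(X)$ and $H^0(kK_{X^{[n]}})=\Sym^nH^0(kK_X)$. So the birational class of $X^{[n]}$ determines $\Alb(X)$ and all plurigenera of $X$.

\item Homology has integer coefficients. For a smooth variety $V$, let $\tau(V)$ be the torsion subgroup of $H_2(V)$. It is dual to the torsion of $H^3(V,\Z)$, so birational morphisms of smooth projective varieties and projections $V\times\PP^a\to V$ induce isomorphisms on $\tau$, see \cite{AM}.
\end{itemize}

\section{Isomorphisms of symmetric powers of singular varieties}

This section proves Theorems \ref{biregular} and \ref{isomorphisms}. For smooth varieties, the first is due to \cite{BSV1}.

\begin{theorem}\label{biregular}
Let $X,Y$ be normal varieties of dimension $\geq 2$, and $n,m\geq 2$. If $X^{(n)}\cong Y^{(m)}$, then $n=m$ and $X\cong Y$.
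\end{theorem}

For $k,e\geq 2$, say that a point of a variety has \emph{type} $(k,e)$ if its analytic germ is that of $(\C^e)^{(k)}\times\C^l$ at the origin, for some $l$. The singular locus of this germ is irreducible of codimension $e$, and the local fundamental group of its smooth part is $S_k$. So the germ determines $(k,e)$. The nearby points of the same type form a submanifold of codimension $(k-1)e$.

\begin{lemma}\label{type}
Let $X_1,\dots,X_r$ be normal of dimension $d\geq 2$, and let $z\in\prod_iX_i^{(a_i)}$ have type $(k,e)$. View $z$ as a $0$-cycle on $\coprod_iX_i$. Then all points of $z$ except one, say $x$, are smooth and of multiplicity $1$. Moreover, one of the following holds:
\begin{enumerate}
\item[(a)] $x$ is smooth of multiplicity $k$, and $e=d$,
\item[(b)] $x$ is singular of multiplicity $1$, and $(k-1)e\leq d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The germ at $z$ is the product of the germs of $X_i^{(\lambda)}$ at $\lambda[x]$, where $x$ runs over the points of $z$ and $\lambda$ is the multiplicity. Such a factor is singular exactly when $\lambda\geq 2$ or $x$ is singular. As the singular locus of the product germ is irreducible, exactly one factor is singular.

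If this factor had $\lambda\geq 2$ and $x$ singular, its singular locus would be the union of the cycles with a repeated point and the cycles containing a singular point. Neither germ contains the other, contradicting irreducibility. If $x$ is smooth, we get (a). Otherwise the germ at $z$ is the product of $(X_i,x)$ with a smooth germ. The type is constant along the smooth factor, which has codimension $d$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{biregular}]
Let $d=\dim X$ and $e=\dim Y$. Since $Y^{(m)}$ has points of type $(m,e)$, Lemma \ref{type} applied to $X^{(n)}$ gives $e\leq d$. By symmetry $d=e$, and so $n=m$.

If $n\geq 3$, the points of type $(n,d)$ in $X^{(n)}$ are exactly the cycles $n[x]$ with $x$ smooth. If $n=2$, there may also be cycles $[x_0]+[x]$ with $x$ smooth, for finitely many isolated singular points $x_0$. In both cases, every irreducible component of the closure of the locus of type $(n,d)$ has normalization $X$. The same holds for $Y$, so $X\cong Y$.
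\end{proof}

\begin{theorem}\label{isomorphisms}
Let $X,Y$ be non-uniruled varieties of dimension $\geq 2$ with canonical singularities, and $n\geq 3$. Then every isomorphism $\phi:X^{(n)}\to Y^{(n)}$ has the form \eqref{twist}.
\end{theorem}

\begin{proof}
We lift $\phi$ to the Cartesian powers, as \cite{BOR} does in the smooth case. Then, in the spirit of \cite{Sa1}, we compare two splittings of the tangent bundle.

\textbf{Step 1:} Let $U$ be the smooth locus of $X$ and $x\in U$. By Lemma \ref{type}, $\phi(n[x])=n[y]$ for a smooth point $y$. The smooth locus of $X^{(n)}$ has fundamental group $\pi_1(U)^n\rtimes S_n$, in which $S_n$ is the local fundamental group at $n[x]$. The same holds for $Y$. So $\phi_*$ maps $S_n$ onto $S_n$. It preserves transpositions, as these generate the local groups at the nearby general singular points. It is therefore inner on $S_n$, and after renumbering the factors of $Y^n$ it is the identity there.

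An element $(1,\dots,1,g)\in\pi_1(U)^n$ commutes with $S_{n-1}$ and with all its own $S_n$-conjugates. Apply $\phi_*$ and project to $S_n$. We get a permutation with the same two properties, and for $n\geq 3$ only the identity has them. So $\phi_*$ maps $\pi_1(U)^n$ into the corresponding subgroup for $Y$, and by symmetry onto it. Thus $\phi$ lifts to the $S_n$-covers of the smooth loci. Normalizing, we get an $S_n$-equivariant isomorphism $\Phi:X^n\to Y^n$.

\textbf{Step 2:} Write $T_{U^n}=\bigoplus_iT_i$, with $T_i$ pulled back from the $i$-th factor. As $H^0(\cO_U)=\C$, the K\"unneth formula gives
\[
\End(T_i)=\End(T_U),\qquad \Hom(T_j,T_i)=H^0(\Omega_U)\otimes H^0(T_U)\quad(i\neq j).
\]
Let $\overline T$ be the quotient of $T_U$ by the subsheaf generated by global sections. The analogous quotient of $T_{U^n}$ is $\bigoplus_i\overline T_i$. By the formulas above, every endomorphism of $T_{U^n}$ induces on it a diagonal matrix with entries in $\End(\overline T)$.

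Via $\Phi$, the $k$-th factor of $Y^n$ defines a projector $P_k$ of $T_{U^n}$. Let $p_{ki}$ be its $i$-th diagonal entry. By equivariance, the $p_{ki}$ with $k\neq i$ are all equal. Since $P_2P_3=0$, we get
\[
p_{21}=p_{21}^2=p_{21}p_{31}=0.
\]
Let $f:X^n\to Y$ be the first component of $\Phi$, and let $A=\Aut^0(Y)$, whose Lie algebra is the space of vector fields on the smooth locus of $Y$. We have shown that $df(T_j)$ is tangent to the $A$-orbits for $j\geq 2$.

\textbf{Step 3:} As $Y$ is not uniruled, $A$ is an abelian variety. It acts faithfully, so a dense open subset of $Y$ is an $A$-torsor over its quotient. By Step 2, for fixed general $x_2^0,\dots,x_n^0$ we have
\[
f(x_1,\dots,x_n)=b(x_1,\dots,x_n)\cdot f(x_1,x_2^0,\dots,x_n^0)
\]
for a unique rational map $b:X^n\dashrightarrow A$. This is a morphism of the form $\sum_ib_i(x_i)$. It is symmetric in $x_2,\dots,x_n$, so $b_2,\dots,b_n$ agree up to constants. Setting $\beta=b_2$, we get $f=(\sum_j\beta(x_j))\cdot h(x_1)$ for a morphism $h:X\to Y$. Equivariance of $\Phi$ gives \eqref{twist}.

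If $h(x_1)=h(x_2)$, then $\Phi(x_1,\dots,x_n)$ is fixed by the transposition $(1\,2)$, so $x_1=x_2$. Thus $h$ is injective. As $Y$ is normal of the same dimension, $h$ is an isomorphism.
\end{proof}

\section{Small modifications of symmetric powers}

Here we reduce most cases of Theorem \ref{A} to the previous section.

\begin{theorem}\label{regularize}
Let $X,Y$ be non-uniruled varieties of dimension $\geq 2$, let $n,m\geq 2$, and let $\phi:X^{(n)}\dashrightarrow Y^{(m)}$ be birational. Then either $X$ and $Y$ are both surfaces of Kodaira dimension $0$, or they have birational models with canonical singularities for which $\phi$ is an isomorphism.
\end{theorem}

We need three lemmas. For the symmetric power of a smooth variety, the singularities in the first are also described in \cite[Theorem 3]{BSV1}. The second is related to \cite[Theorem 30]{Ko}, which treats small modifications over one of the factors.

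\begin{lemma}\label{terminal}
Let $X$ have canonical singularities and dimension $d\geq 2$. Then $Z=\prod_iX^{(a_i)}$ has canonical singularities. If $X$ is quasi-minimal and $d\geq 3$, then $Z$ is quasi-minimal. If $X$ is not uniruled, neither is $Z$.
\end{lemma}

\begin{proof}
Let $\widetilde X\to X$ be a resolution, and $\mu:\widetilde Z=\prod_i\widetilde X^{(a_i)}\to Z$. A cycle of length $l$ contributes $d(l-1)/2$ to the age of a permutation at a fixed point. By the Reid--Tai criterion, $\widetilde Z$ is canonical, and terminal if $d\geq 3$.

The quotient maps from the Cartesian powers are \'etale in codimension one. So $K_{\widetilde Z}-\mu^*K_Z$ is effective, and it contains every $\mu$-exceptional divisor if $X$ is terminal. Hence $Z$ is canonical, and it is terminal if $X$ is terminal and $d\geq3$.

A $\Q$-Cartier divisor on $X$ gives one on $Z$, by summing its pullbacks to the Cartesian power and descending. This operation is linear, takes $K_X$ to $K_Z$, and preserves effectivity and movability. The remaining claims follow, as a variety with canonical singularities is non-uniruled exactly when its canonical class is pseudoeffective \cite{BDPP}.
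\end{proof}

\begin{lemma}\label{product}
Let $X_1,\dots,X_N$ and $W$ have canonical singularities, and let $\prod_kX_k\dashrightarrow W$ be small. Then there are small maps $X_k\dashrightarrow X_k'$ to varieties with canonical singularities such that the induced map $\prod_kX_k'\dashrightarrow W$ is an isomorphism.
\end{lemma}

\begin{proof}
Both varieties map to $A=\prod_k\Alb(X_k)$; call both morphisms $\alpha$. For smooth $V_1,V_2$, the group $\Pic(V_1\times V_2)$ is generated by pullbacks from $V_1$, from $V_2$ and from $\Alb(V_1)\times\Alb(V_2)$. Apply this to resolutions of the $X_k$. If $H$ is ample on $W$, its transform on $\prod_kX_k$ is then linearly equivalent to
\[
\sum_k\mathrm{pr}_k^*L_k+\alpha^*\Theta,
\]
with $L_k$ a Weil divisor on $X_k$ and $\Theta$ a divisor on $A$. Choose divisors $\Theta_k$ on $\Alb(X_k)$ such that $\sum_k\mathrm{pr}_k^*\Theta_k-\Theta$ is ample. Adding its pullback to $H$ and taking a multiple, we may assume that $H$ is very ample and $\Theta=0$.

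As the map is small, $H^0(W,H)=\bigotimes_kH^0(X_k,L_k)$. So $W$ is the Segre product of the images $X_k'$ of the $X_k$ under $|L_k|$. Each $X_k'$ is normal with canonical singularities because $W$ is. Each map $X_k\dashrightarrow X_k'$ is small because their product is.
\end{proof}

\begin{lemma}\label{small}
Let $X$ and $Z'$ have canonical singularities, with $\dim X\geq 2$, and let $\prod_iX^{(a_i)}\dashrightarrow Z'$ be small. Then there are small maps $X\dashrightarrow X_i$ to varieties with canonical singularities such that the induced map $\prod_iX_i^{(a_i)}\dashrightarrow Z'$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $W$ be the normalization of $Z'$ in the function field of $\prod_iX^{a_i}$. The group $\prod_iS_{a_i}$ acts regularly on $W$ with quotient $Z'$. The map $\prod_iX^{a_i}\dashrightarrow W$ is small and $W\to Z'$ is \'etale in codimension one. So $W$ has canonical singularities by \cite[Proposition 5.20]{KM}.

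By Lemma \ref{product}, $W$ is a product of small modifications $X_k'$ of the copies of $X$. If $k$ and $l$ belong to the same block $X^{a_i}$, their transposition acts regularly on $W$, so the natural map $X_k'\dashrightarrow X_l'$ is an isomorphism. Thus $W=\prod_iX_i^{a_i}$ equivariantly, and we take the quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regularize}]
Take $X$ and $Y$ quasi-minimal, so smooth and minimal if they are surfaces. By symmetry, assume $\dim X\geq\dim Y$.

\textbf{Case 1:} $\dim X\geq 3$. Then $X^{(n)}$ is quasi-minimal by Lemma \ref{terminal}. By Lemma \ref{small}, every quasi-minimal model of $X^{(n)}$ is the $n$-th symmetric power of a model of $X$, and in particular is singular. If $Y$ were a surface, $Y^{[m]}$ would be a smooth quasi-minimal model. So $\dim Y\geq 3$. Then $Y^{(m)}$ is quasi-minimal, and Lemma \ref{small} applies to $\phi$.

In the remaining cases $X$ and $Y$ are surfaces, $n=m$, and $\kappa(X)=\kappa(Y)$.

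\textbf{Case 2:} $\kappa(X)=2$. Replace $X,Y$ by their canonical models. Then $X^{(n)}$ and $Y^{(n)}$ have canonical singularities and ample canonical class, so $\phi$ is an isomorphism.

\textbf{Case 3:} $\kappa(X)=1$. Let $X\to C$ and $Y\to C'$ be the elliptic fibrations. A multiple of $K_X$ is the pullback of an ample divisor on $C$, so $g:X^{[n]}\to C^{(n)}$ is the map to the canonical model. Hence the small map $\phi:X^{[n]}\dashrightarrow Y^{[n]}$ lies over an isomorphism $C^{(n)}\to C'^{(n)}$.

We compute $g^*P$ for each prime divisor $P\subset C^{(n)}$. Since $X^{(n)}\to C^{(n)}$ is equidimensional, each component of $g^*P$ dominates $P$.
\begin{itemize}
\item If $P$ is the discriminant, then $g^*P=\Delta_X+2\Sigma$, where $\Sigma$ is the closure of the locus of reduced subschemes with two points on one smooth fibre. Indeed, $P$ has local equation $(c_1-c_2)^2$. The function $c_1-c_2$ has order one along the preimage of $\Sigma$ in $X^n$, and along the exceptional divisor of the blow-up of $\{x_1=x_2\}$. The quotient by $S_n$ is unramified along the first divisor and has ramification index $2$ along the second.
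\item If $P=c+C^{(n-1)}$, then $g^*P$ has the same number of components, with the same multiplicities, as the fibre $X_c$. By Kodaira's classification, a fibre with exactly two components has equal multiplicities.
\item For any other $P$, the general fibre over $P$ is a product of smooth curves, so $g^*P$ has one component.
\end{itemize}
So the discriminant is the only $P$ whose pullback has exactly two components, of different multiplicities. It follows that $\phi(\Delta_X)=\Delta_Y$, that is, $X^{(n)}\dashrightarrow Y^{(n)}$ is small. Lemma \ref{small} finishes the proof.
\end{proof}

\section{Hilbert schemes of bielliptic surfaces}

We now turn to Kodaira dimension $0$, beginning with the following theorem.

\begin{theorem}\label{bielliptic}
Let $X,Y$ be bielliptic surfaces and $n\geq 2$. If $X^{[n]}\sim Y^{[n]}$, then $X\cong Y$.
\end{theorem}

The first lemma uses the correspondence between ages and valuations from \cite{IR}.

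\begin{lemma}\label{valuation}
Let $M,M'$ be smooth varieties with torsion canonical class, on which a cyclic group $\langle c\rangle$ of order $n\geq2$ acts. Let $\phi:M\dashrightarrow M'$ be an equivariant birational map. Suppose the fixed loci $S,S'$ are nonempty and connected, and $\zeta=e^{2\pi i/n}$ is an eigenvalue of $c^*$ on both conormal bundles. Then there is a divisorial valuation $v$ of $\C(M)=\C(M')$ with centres $S$ and $S'$, whose residue field is purely transcendental over both $\C(S)$ and $\C(S')$. It is preserved by every automorphism of $M$ commuting with $c$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the set of divisorial valuations $v$, with value group $\Z$, such that $c^*f/f$ is a $v$-unit with residue $\zeta^{v(f)}$ for every rational function $f\neq 0$. The centre of $v\in\mathcal V$ on $M$ is fixed pointwise, so it lies in $S$. At a closed point of the centre choose local coordinates $x_i$ with $c^*x_i=\zeta^{a_i}x_i$ and $0\leq a_i<n$. Then $S$ is defined by the $x_i$ with $a_i>0$, and $\sum_ia_i$ does not depend on the point.

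We have $v(x_i)\equiv a_i\pmod n$, so $v(x_i)\geq a_i$. Since a simple normal crossing pair is log canonical, the log discrepancy satisfies
\[
A_M(v)\geq\sum_{a_i>0}v(x_i)\geq\sum_ia_i.
\]
Equality holds exactly when $v$ is the monomial valuation along $S$ with weights $a_i$. That valuation belongs to $\mathcal V$, because one weight, say $a_1$, equals $1$. So $A_M$ has a unique minimizer on $\mathcal V$. Its residue field is generated over $\C(S)$ by the algebraically independent elements $x_i/x_1^{a_i}$, with $i\neq1$ and $a_i>0$.

The same applies to $M'$. The map $\phi$ identifies nowhere vanishing pluricanonical forms, so $A_M=A_{M'}$ and the two minimizers agree. The last statement follows from uniqueness.
\end{proof}

\begin{lemma}\label{torsion}
Let $\pi:X\to S$ be an \'etale cover of smooth surfaces of degree $n\geq2$, and define $i:S\to X^{[n]}$ by $i(s)=\pi^{-1}(s)$. Suppose the transfer $H_1(S)\to H_1(X)$ kills torsion. Then $i_*:\tau(S)\to\tau(X^{[n]})$ and the transfer $\pi^!:\tau(S)\to\tau(X)$ have the same kernel.
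\end{lemma}

\begin{proof}
We first show that $H_2(X^{[n]})\to H_2(X^{(n)})$ is injective on torsion. The fibres of the Hilbert--Chow morphism are products of the varieties $F_l$ of length $l$ subschemes supported at one point. By \cite{ES}, $F_l$ is connected, $H_1(F_l)=0$, and $H_2(F_l)=\Z$ for $l\geq 2$. The Leray spectral sequence with coefficients in $\Q/\Z$ then shows that our kernel is generated by the images of the groups $H_2(F_l)$.

For a small ball $U$, the inclusion $F_l\subset U^{[l]}$ is a homotopy equivalence. A general exceptional line $\delta$ generates $H_2(U^{[l]})$, since $\det\cO^{[l]}$ has degree $-1$ on it. So the kernel is $\Z\delta$, which is torsion free.

Next, $H_2(X^{(n)})\to H_2(X^{(\infty)})$ is injective by \cite{Do}, where $X^{(\infty)}$ is the infinite symmetric product. By \cite{DT}, $\pi_j(X^{(\infty)})=H_j(X)$ for $j\geq1$. The Hurewicz map has a retraction $H_j(X^{(\infty)})\to H_j(X)$, which takes a family of $0$-cycles to the cycle it sweeps out. Its composite with $H_j(S)\to H_j(X^{(\infty)})$ is the transfer. Hopf's exact sequence $\pi_2\to H_2\to H_2(\pi_1)$ now gives an injection
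\[
\tau(X^{[n]})\hookrightarrow H_2(X)\oplus H_2\big(H_1(X)\big),
\]
where the last term is group homology. On $\tau(S)$ the first component is $\pi^!$. The second vanishes, because $\pi_1(S)\to H_1(X)$ factors through a free abelian group, whose $H_2$ is torsion free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bielliptic}]
Write $X=(E\times F)/G$, where $E,F$ are elliptic curves and $G\subset E$ is a finite subgroup acting faithfully on $F$ with $F/G\cong\PP^1$. Let $\chi:G\to\C^*$ be the character of $H^0(K_F)$. Define $E',F',G',\chi'$ likewise for $Y$. Put $M=X^{[n]}$ and $M'=Y^{[n]}$, and let $\phi:M\dashrightarrow M'$ be birational, hence small.

\textbf{Step 1:} We recover $(E,G,\chi)$. Vector fields on $M$ give $S_n$-invariant vector fields on $X^n$, so $\Aut^0(M)=\Aut^0(X)=E$. A small map identifies vector fields, and hence their flows. So we may identify $E'$ with $E$ in such a way that $\phi$ is equivariant.

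Under the Albanese map $M\to E/G$, an element $e\in E$ acts as translation by the image of $ne$. As $E$ is divisible, the induced isomorphism $E/G\to E/G'$ commutes with the quotient maps, so $G=G'$. Finally, $K_M$ is the pullback of the flat line bundle on $E/G$ attached to $\chi$, so $\chi=\chi'$.

It now suffices to show that $F$ and $F'$ are isomorphic as curves with $G$-action. Let $G_0=\ker\chi$, and let $k\in\{2,3,4,6\}$ be the order of $\chi$. Choose $g\in G$ with $\chi(g)$ of order $k$, and take fixed points of $g$ as origins of $F$ and $F'$. Then $G=\langle g\rangle\times G_0$, and $G_0$ acts by translations by points of $F^g$.

If $k\geq 3$, then $F=\C/\Z[\chi(g)]$, with $g$ acting by multiplication. The group $F^g$ has order at most $3$, so the embedding $G_0\to F^g$ is unique up to the automorphism $-1$ of $F$, and we are done. So assume $k=2$. Then $G\subset E[2]$ and $|G_0|\leq 2$, and we must recover $F$ with its subgroup $G_0$.

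\textbf{Step 2:} We recover a quotient of $X$. Choose a cyclic subgroup $H\subset E$ of order $n$ with $H\cap G\subset G_0$. For odd $n$ any choice works. For even $n$, take the element of order $2$ in $H$ to lie in $G_0$ if $G_0\neq0$, and outside $G$ otherwise.

The group $H$ acts freely on $X$ and $Y$. Invariant subschemes descend to the quotients, so the fixed loci of $H$ in $M$ and $M'$ are the bielliptic surfaces $S=X/H$ and $S'=Y/H$. At a fixed point, the tangent space is twice the regular representation of $H$. Thus Lemma \ref{valuation} gives an $E$-invariant valuation $v$. As $S$ and $S'$ are not uniruled, $\C(S)=\C(S')$ inside the residue field of $v$. As both surfaces are minimal, we get an $E$-equivariant isomorphism $\theta:S\to S'$.

After composing with a translation, $\theta$ identifies the Albanese fibres $F/(H\cap G)$ and $F'/(H\cap G)$, compatibly with $G$. This finishes the proof if $H\cap G=0$.

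\textbf{Step 3:} Suppose $H\cap G=G_0$ has order $2$. Write $F=\C/\Pi$ and $F/G_0=\C/\overline\Pi$, so that $2\overline\Pi\subset\Pi\subset\overline\Pi$. We must recover the sublattice $\Pi$. Let $\pi:X\to S$ be the quotient map and $i:S\to M$, $i':S'\to M'$ the inclusions.

The surface $S$ is the quotient of $E/H\times F/G_0$ by an involution acting as $-1$ on the second factor. So $\pi_1(S)=\overline\Pi\rtimes\Z^2$, and the torsion subgroup of $H_1(S)$ is $\overline\Pi/2\overline\Pi$. The torsion of $H_1(X)$ is the image of $\Pi$, so $\pi_*$ maps it onto $\Pi/2\overline\Pi$. By Poincar\'e duality, $\tau(S)$ is dual to $\overline\Pi/2\overline\Pi$, and $\ker(\pi^!|_{\tau(S)})$ is the annihilator of $\Pi/2\overline\Pi$.

The preimage under $\pi$ of an Albanese fibre of $S$ consists of $n/2$ translates of $F$. So the transfer of $\alpha\in\overline\Pi$ is $n/2$ times the class of $2\alpha\in\Pi$. The group $\pi_1(X)$, acting on $\C^2$, contains elements
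\[
(z,w)\mapsto(z+z_0,w+\alpha),\qquad (z,w)\mapsto(z+z_1,-w),
\]
whose commutator is translation by $(0,2\alpha)$. Hence $2\alpha$ vanishes in $H_1(X)$, and Lemma \ref{torsion} applies. We conclude that $\Pi/2\overline\Pi$ is the annihilator of $\ker(i_*|_{\tau(S)})$. The same holds for $Y$.

It remains to check that $\theta$ identifies $\ker i_*$ with $\ker i'_*$. Translations act trivially on homology, so we may ignore them. Take a smooth common resolution $W$ of $M$ and $M'$ on which $v$ is a smooth prime divisor $D$. The maps $D\to S$ and $D\to S'$ differ by $\theta$. Both induce isomorphisms on $\tau$, and so do $W\to M$ and $W\to M'$. Thus both kernels correspond to the kernel of $\tau(D)\to\tau(W)$.

So the double covers $F\to F/G_0$ and $F'\to F'/G_0$ are isomorphic, and $X\cong Y$.
\end{proof}

\section{Hilbert schemes of Enriques surfaces}

This section is devoted to the last case.

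\begin{theorem}\label{enriques}
Let $X,Y$ be Enriques surfaces and $n\geq 2$. If $X^{[n]}\sim Y^{[n]}$, then $X\cong Y$.
\end{theorem}

Let $N=U\oplus U(2)\oplus E_8(2)$, where $U$ is the hyperbolic plane and $E_8$ is negative definite. Let $Q\subset\PP(N_\C)$ be the quadric of isotropic lines. Let $\cD$ be one of the two components of $\{\omega\in Q\mid(\omega,\overline\omega)>0\}$, and $O^+\subset O(N)$ its stabilizer. Removing from $\cD$ the hyperplanes orthogonal to $(-2)$-vectors of $N$ leaves a connected open set $\cD^\circ$.

Let $\widetilde X\to X$ be the K3 cover. A \emph{marking} of $X$ is an isometry from the anti-invariant part of $H^2(\widetilde X,\Z)$ to $N$ which takes $H^{2,0}$ to a point $\omega\in\cD$, the \emph{period}. We use three theorems of Horikawa, see \cite{Nm} and \cite[Chapter VIII]{BHPV}. The periods are exactly the points of $\cD^\circ$. The period map of a Kuranishi family is a local isomorphism. Two surfaces whose periods lie in the same $O^+$-orbit are isomorphic.

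Let $\widetilde M$ be the universal cover of $M=X^{[n]}$, of degree $2$, and let $\Omega$ be a holomorphic volume form on it. Put
\[
P(X)=\Big\{\int_\gamma\Omega\ \Big|\ \gamma\in H_{2n}(\widetilde M)\Big\}\subset\C.
\]
Birational maps lift to universal covers, and birational morphisms of smooth projective varieties are surjective on homology. So, up to a scalar, $P(X)$ depends only on the birational class of $X^{[n]}$.

Let $R$ be the $\Q$-vector space of degree $n$ forms on $N_\Q$, modulo multiples of the equation of $Q$. Thus $R_\C=H^0(Q,\cO(n))$.

\begin{lemma}\label{periods}
There is an $O^+$-invariant lattice $\Lambda\subset R$ of full rank such that, for every marked Enriques surface $X$ with period $\omega$, we have $P(X)=\{\lambda(\omega)\mid\lambda\in\Lambda\}$ up to a scalar.
\end{lemma}

\begin{proof}
Let $W\subset(\Z/2)^n\rtimes S_n$ be the subgroup of elements with an even number of nontrivial entries in $(\Z/2)^n$. Then $\widetilde M$ is a resolution of $\widetilde X^n/W$, which is a rational homology manifold. We get injections
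\[
\Sym^nN_\Q\hookrightarrow H^{2n}(\widetilde X^n,\Q)^W\hookrightarrow H^{2n}(\widetilde M,\Q),
\]
which, after complexification, take $\omega^n$ to the class of a volume form. Pairing with $H_{2n}(\widetilde M)$ gives a full lattice of degree $n$ forms on $N_\Q$. Its image $\Lambda_X$ in $R$ computes $P(X)$ as claimed, and is locally constant in families of marked surfaces.

At a very general $\omega\in\cD^\circ$, the only isometries of $N$ preserving the line $\omega$ are $\pm1$. So two marked surfaces with this period are isomorphic, with markings equal up to sign, and give the same lattice. Using Kuranishi families, we deduce that $\Lambda_X$ depends only on the period at every point of $\cD^\circ$, and is locally constant. As $\cD^\circ$ is connected, it is constant. Changing the marking shows that it is $O^+$-invariant.
\end{proof}

\begin{lemma}\label{stabilizer}
Let $g$ be a similitude of $N_\Q$ which preserves $\cD$ and takes $\Lambda$ to a rational multiple of itself. Then $g\in\Q^*\cdot O^+$.
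\end{lemma}

\begin{proof}
Following Allcock \cite{Al}, we double the form on $N_\Q$ and work with
\[
L=N^\vee(2)=U(2)\oplus U\oplus E_8,
\]
which has the same isometries as $N$. Let $f_1,f_2$ and $f_3,f_4$ be the standard isotropic bases of $U(2)$ and $U$. The lattice $L_1=L+\Z\frac{f_1+f_2}{2}$ is odd unimodular, with even sublattice $L$.

\underline{\textit{Claim:}} Every $O^+$-invariant lattice $L'$ of full rank in $N_\Q$ is a rational multiple of $L$, $L_1$ or $L^\vee$.

Reflections of $L$ in negative vectors belong to $O^+$. Consider the $(-2)$-vectors $r$ and $r+f_j$, with $r$ a root of $E_8$. They span $L$. They lie in one $O^+$-orbit, since two $(-2)$-vectors with product $\pm1$ are conjugate under their reflections. So there is $c\in\Q^*$ with $L'\cap\Q\rho=c\Z\rho$ for each of these vectors $\rho$. Reflecting $x\in L'$ in $\rho$ gives $(x,\rho)\rho\in L'$, so $(x,\rho)\in c\Z$. Hence $cL\subset L'\subset cL^\vee$. The group $L^\vee/L\cong(\Z/2)^2$ has generators $f_1/2$ and $f_2/2$, which are swapped by the reflection in $f_1-f_2$. The Claim follows.

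Let $\Gamma$ be the group of all similitudes as in the statement, and $\Gamma_0\supset O^+$ its normal subgroup of isometries. An isometry has determinant $\pm1$ on $R$, so $\Gamma_0$ preserves $\Lambda$ itself. The representation of the orthogonal group on $R$ has finite kernel, so it is a finite morphism. Thus the matrix entries on $N_\Q$ are integral over the coordinate ring of $GL(R)$, and have bounded denominators on $\Gamma_0$. It follows that $\sum_{\gamma\in\Gamma_0}\gamma L$ is a $\Gamma_0$-invariant lattice. Each lattice in the Claim determines $L$, so $\Gamma_0=O^+$.

Now $g$ normalizes $O^+$, so $gL$ is a multiple of $L$, $L_1$ or $L^\vee$. When their forms are scaled to be integral and primitive, these lattices have discriminants $4$, $1$ and $2^{10}$. Hence $gL=cL$ for some $c\in\Q^*$. The multiplier of $g/c$ is then $\pm1$, and it is $1$ because the signature is $(2,10)$.
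\end{proof}

For a special surface, evaluation at $\omega$ is not injective on $\Lambda$, so $P(X)$ loses information. We therefore deform the birational map. The method of deforming flops comes from \cite[\S11]{KM92}.

\begin{lemma}\label{deform}
Suppose $X^{[n]}\sim Y^{[n]}$, and let $(X_t)$ be the Kuranishi family of $X=X_0$. Over a small ball around $0$ there is a family $(Y_t)$ of Enriques surfaces with $Y_0=Y$ and $X_t^{[n]}\sim Y_t^{[n]}$ for all $t$.
\end{lemma}

\begin{proof}
As $H^2(\cO_X)=H^2(T_X)=0$, we may take $(X_t)$ to be a projective family over a smooth algebraic base $B$. We freely replace $B$ by \'etale neighbourhoods of $0$. By \cite{Ka}, the birational map is a composition of flops
\[
X^{[n]}=M_0\dashrightarrow M_1\dashrightarrow\cdots\dashrightarrow M_l=Y^{[n]}
\]
of projective $\Q$-factorial terminal varieties. We construct flat projective families $\cM_i\to B$ with central fibre $M_i$, with $2K_{\cM_i}$ trivial, and with fibres birational to the $X_t^{[n]}$. For $\cM_0$ take the relative Hilbert scheme.

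Suppose $\cM_i$ is given, and let $M_i\to Z\leftarrow M_{i+1}$ be the flop. As $H^2(\cO_{M_i})=H^2(\cO_{M_0})=0$, line bundles on $M_i$ extend to $\cM_i$. Extend the pullback of a very ample bundle on $Z$. By Kawamata--Viehweg vanishing, the sections of all its powers extend. They define a contraction $\cM_i\to\cZ$ onto a flat deformation of $Z$, which is small on all fibres near $0$. The variety $Z$ is terminal. By deformation invariance of terminal singularities \cite[VI.5]{Nk}, so are $\cZ$ and its restrictions to smooth subvarieties of $B$, near $Z$.

Choose a Cartier divisor $D$ on $M_i$ whose transform on $M_{i+1}$ is ample over $Z$, and extend its class to $\cM_i$. By \cite{BCHM}, there is a small projective morphism $\cM_{i+1}\to\cZ$ on which the transform of this class is $\Q$-Cartier and relatively ample. Like $\cM_i\to\cZ$, it is an isomorphism over the locus where $\cZ\to B$ is smooth.

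We check that its central fibre is $M_{i+1}$. Let $\cM'\to\cZ'$ be its restriction to a smooth hypersurface of $B$ through $0$. The pair $(\cZ,\cZ')$ is plt by inversion of adjunction, hence so is its crepant pullback $(\cM_{i+1},\cM')$. So $\cM'$ is normal, see \cite[5.50 and 5.51]{KM}. The birational morphism $\cM'\to\cZ'$ is crepant and $\cZ'$ is terminal, so it is small. Repeating with further hypersurfaces, we find that the central fibre is a normal variety, small over $Z$, on which the transform of $D$ is relatively ample. So it is $M_{i+1}$. It is cut out by a regular sequence, so the family is flat near $0$. The nearby fibres are therefore integral, and birational to those of $\cZ$.

At the end, $\cM_l$ is a deformation of $Y^{[n]}$. Since $H^1(\cO_Y)=H^0(-K_Y)=0$, Fantechi's theorem \cite{Fa} says that every small deformation of $Y^{[n]}$ is the relative Hilbert scheme of a deformation of $Y$.
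\end{proof}

\begin{proof}[Proof of Theorem \ref{enriques}]
Take families as in Lemma \ref{deform} and mark them. Let $\omega_t,\omega_t'\in\cD$ be their periods. The $\omega_t$ fill an open subset of $Q$, so for very general $t$, evaluation at $\omega_t$ is injective on $\Lambda$. The groups $P(X_t)$ and $P(Y_t)$ are proportional. By Lemma \ref{periods} and comparison of ranks, evaluation at $\omega_t'$ is injective too. So there are $u_t\in GL(\Lambda)$ and $c_t\in\C^*$ with
\[
\lambda(\omega_t')=c_t\,(u_t\lambda)(\omega_t)\qquad\text{for all }\lambda\in\Lambda.
\]
Let $\nu:Q\hookrightarrow\PP(R_\C^\vee)$ be the Veronese embedding. The equation says that $\nu(\omega_t')=u_t^\vee\nu(\omega_t)$. For a fixed element of $GL(\Lambda)$ this is a closed analytic condition on $t$. As $GL(\Lambda)$ is countable, Baire's theorem gives a single $u$ for which it holds for all $t$, including $t=0$.

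The $\omega_t$ are Zariski dense in $Q$, so $u^\vee$ preserves $\nu(Q)$. It induces an automorphism of $Q$ defined over $\Q$, which comes from a similitude $g$ of $N_\Q$. Since $\nu(Q)$ spans the projective space, the action of $g$ on $R$ is proportional to $u$. Also $g\omega_0=\omega_0'$, so $g$ preserves $\cD$. By Lemma \ref{stabilizer}, $\omega_0$ and $\omega_0'$ lie in the same $O^+$-orbit. Hence $X\cong Y$.
\end{proof}

\section{Distinguishing symmetric powers birationally}

We now deduce the theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{terminal}, $X^{(n)}$ is not uniruled, so neither is $Y$. By Theorems \ref{regularize} and \ref{biregular}, we may assume that $X$ and $Y$ are minimal surfaces of Kodaira dimension $0$. Then $n=m$. The surfaces have the same $p_g$ and $q$, so they are both K3, both abelian, both bielliptic or both Enriques. In the abelian case, $X\cong\Alb(X^{[n]})\cong Y$. The last two cases are Theorems \ref{bielliptic} and \ref{enriques}.
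\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For K3 surfaces, the criterion in (2) is \cite[Corollary 9.9]{Mk}. By Theorem \ref{A}, only the case $X\sim C\times\PP^1$ and $Y\sim C'\times\PP^1$ remains. Comparing Albanese varieties, we may assume that $C$ and $C'$ have the same genus $g$.

Over the reduced cycles, $(C\times\mathbb A^1)^{(n)}\to C^{(n)}$ is a vector bundle, so $X^{[n]}\sim C^{(n)}\times\PP^n$. If $n\geq g$, this is birational to $J(C)\times\PP^{2n-g}$, which gives (3). If $n<g$, then $C^{(n)}$ and $C'^{(n)}$ are birational to subvarieties of the Jacobians, so they are not uniruled. Thus $X^{[n]}\sim Y^{[n]}$ implies $C^{(n)}\sim C'^{(n)}$, and $C\cong C'$ by \cite{Mt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Combine Theorems \ref{regularize} and \ref{isomorphisms}. If $q(X)=0$, then $\beta$ is constant. If $X$ is of general type, then $\Aut^0(Y)$ is trivial. In both cases $b$ can be absorbed into $h$.
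\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Take $X$ quasi-minimal, of dimension $d$. The two products are not uniruled, so they are birational. In particular $\sum_ia_i=\sum_jb_j$.

\textbf{Case 1:} $d\geq 3$. By Lemmas \ref{terminal} and \ref{small}, we have $\prod_jX^{(b_j)}\cong\prod_iX_i^{(a_i)}$ for small modifications $X_i$ of $X$. For $k\geq 3$, Lemma \ref{type} shows that the locus of type $(k,d)$ has one irreducible component for each $i$ with $a_i\geq k$. So each $k\geq 3$ occurs equally often in the two multisets.

The multiplicities of $1$ and $2$ then agree as well, provided $r=s$. If $q(X)>0$, this follows by comparing the irregularities $rq(X)$ and $sq(X)$. If $q(X)=0$, then $\Cl(X)_\Q$ is nonzero and finite dimensional, and $\Cl(\prod_iX^{(a_i)})_\Q=\Cl(X)_\Q^{\oplus r}$. Small maps preserve class groups, so again $r=s$.

\textbf{Case 2:} $d=2$. Here the argument of \cite{Sa1} carries over. By \cite[Theorem 6.1]{Sa1}, there is $e\in\{0,1,2\}$, equal to $2$ exactly for abelian $X$, with the following property: for every $k\geq 2$, $T_{X^{[k]}}$ is the sum of $\cO^{\oplus e}$ and an indecomposable bundle of rank $2k-e$. Pullback along a projection preserves indecomposability, as one sees by restricting to a section. By the Krull--Schmidt theorem \cite{At}, the multiplicity of $k\geq2$ among the $a_i$ is thus the number of indecomposable summands of rank $2k-e$ in the tangent bundle of $\prod_iX^{[a_i]}$.

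The birational map to $\prod_jX^{[b_j]}$ is small, since both varieties are smooth with nef canonical class. Endomorphisms of a vector bundle extend across codimension two, so this map identifies the direct sum decompositions of the tangent bundles. Hence the multiplicities agree for $k\geq 2$, and by dimension also for $k=1$.

For algebraic independence we use the homomorphism of \cite{LL} from the Grothendieck ring to the monoid ring of stable birational classes, which takes a smooth projective variety to its class. Give $[X^{(n)}]$ weight $nd$. A monomial of weight $w$ maps to the class of the corresponding product, plus a combination of classes of varieties of dimension $<w$. A non-uniruled variety of dimension $w$ is not stably birational to one of smaller dimension. So in a nonzero polynomial, the monomials of top weight contribute distinct basis elements, which no other term can cancel.
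\end{proof}

\begin{remark}
Theorem \ref{C} fails for $n=2$. For $X=X_1\times X_2$, exchanging the $X_2$-coordinates of the two points is a non-natural automorphism, as observed in \cite{BOR}. For bielliptic and Enriques surfaces, our proofs recover $X$ but do not describe $\Bir(X^{[n]})$.
\end{remark}

\begin{remark}
If the maximal rationally connected quotient $V$ of $X$ has dimension $\geq 2$, then that of $X^{(n)}$ is $V^{(n)}$, by Lemma \ref{terminal}. So Theorem \ref{A} applies to these quotients also when $X$ is uniruled. Our methods say nothing about Question \ref{q} for rationally connected varieties.
\end{remark}

\end{document}
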